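\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\dep}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Pivotal measures and the near-critical scaling limit]{Pivotal measures and the near-critical scaling limit for metric graph Gaussian free fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

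\begin{abstract}
Consider the level-sets of the Gaussian free field on the metric graph of $\mathbb Z^d$, $d\in\{3,4,5\}$, at spatial scale $N$ and at heights of order $N^{1-d/2}$. We prove that their clusters converge in law jointly at all such heights, and we describe the limit. The pivotal edges between two macroscopic clusters, with their natural weights, converge to a measure given by an explicit formula in terms of the two limiting clusters. Lowering the height glues each pair of clusters at the points of a Poisson process driven by this measure, and this gluing determines all lower level-sets. These are the analogues, in dimensions three to five, of the pivotal measure and the near-critical ensemble constructed in the plane by Garban, Pete and Schramm.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\in\{3,4,5\}$ and put $\alpha=\frac d2-1$. The metric graph $\widetilde{\mathbb Z}^d$ is obtained from $\mathbb Z^d$ by turning each edge $e$ into an interval $I_e$. Its Gaussian free field (GFF) $\widetilde\phi$ was introduced by Lupu \cite{Lupu}. On $\mathbb Z^d$ it is the centered Gaussian field whose covariance is the Green's function of simple random walk, and neighboring values are joined by Brownian bridges.

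The level-set $\{\widetilde\phi>h\}$ percolates exactly when $h<0$, and much is known at $h=0$. By \cite{DW,DPR,DPRone,CDone},
\begin{equation}\label{onearm}
\PP(\text{the sign cluster of a given site reaches distance }n)\asymp n^{-\alpha}.
\end{equation}
By \cite[Theorem 1.1]{CDtwo}, if two points are at graph distance $\chi\le L$ and $n$ is large, then
\begin{equation}\label{twoarm}
\PP(\text{they lie in distinct sign clusters that reach distance }n)\le C(L)\,\chi^{3/2}n^{-\frac d2-1}.
\end{equation}
The number of pivotal edges at scale $N$ is of order $N^{\alpha}$ \cite{CDsep}. Accordingly, heights of order $N^{-\alpha}$ form the near-critical window, in agreement with the exponents found in \cite{DPR}. Recently Cai and Ding \cite{CDlim} proved that the sign clusters have a conformally invariant scaling limit in the Hausdorff sense, settling the central conjecture of \cite{Werner}. The dimension of the limiting clusters is studied in \cite{CDlim,DPRdim}.

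That limit describes a single height. Many of its clusters touch, and it does not say which of them merge when the height is lowered. For planar Bernoulli percolation, Camia, Fontes and Newman \cite{CFN} proposed to obtain the near-critical limit by marking pivotal points in a Poissonian way. Garban, Pete and Schramm \cite{GPS1,GPS2} carried this out, building on \cite{Kesten}, by methods that rely on planarity. The construction of a pivotal measure in the present model is proposed as a further step in \cite{CDlim}. We answer two questions.
\begin{enumerate}
\item[\textbf{Q1}:] Do the pivotal edges between two clusters have a scaling limit, and can it be read off from the clusters?
\item[\textbf{Q2}:] Do the level-sets converge jointly at different heights, and how are the limits related?
\end{enumerate}

\subsection{Pivotal measures}
For real $N\ge1$, let $\mathbb G_N\subset\R^d$ be the metric graph of $V_N=N^{-1}\mathbb Z^d$. Let $\phi$ be the field $\widetilde\phi$ transported to $\mathbb G_N$ and multiplied by $N^\alpha/\sqrt{2d}$. Then $\phi$ converges to the continuum GFF $\Phi$ with covariance $(-\Delta)^{-1}$, and heights of order one are near-critical.

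A \emph{$\lambda$-cluster} is a bounded component $\cC$ of $\{\phi>\lambda\}$ that contains a vertex. Its \emph{mass} is the measure
\[
\mu_\cC=N^{-d}\sum_{x\in\cC\cap V_N}(\phi_x-\lambda)\,\delta_x .
\]
Let $\Xi^\lambda_N$ be the point process of the pairs $(\overline\cC,\mu_\cC)$. An edge $e=\{x,y\}$ is \emph{pivotal} for two distinct $\lambda$-clusters $\cC,\cC'$ if $x\in\cC$ and $y\in\cC'$. Its \emph{depth} is $\dep_e=\lambda-\min_{I_e}\phi$. Identifying an edge with its midpoint, we set
\begin{equation}\label{defpi}
\pi^N_{\cC,\cC'}=N^{2-d}\sum_{e=\{x,y\}\text{ pivotal}}(\phi_x+\phi_y-2\lambda)\,\delta_e .
\end{equation}
The weight of an edge is half the rate at which it opens as the height decreases; see \eqref{depth1}. A typical weight is of order $N^{-\alpha}$.

Sets carry the Hausdorff topology and measures the weak topology. Write $B_R=B(0,R)$. The \emph{window} $\cW(R,\eta)$ consists of the clusters contained in $B_R$ with diameter at least $\eta$. Convergence of point processes is tested against bounded continuous functions supported in a window. An object indexed by two clusters is regarded as a mark attached to that pair.

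\begin{theorem}\label{thm1}
Let $d\in\{3,4,5\}$ and $\lambda\in\R$. As $N\to\infty$, the triple $(\phi,\Xi_N^\lambda,(\pi^N_{\cC,\cC'}))$ converges in law to a limit $(\Phi,\Xi^\lambda,(\pi_{\cC,\cC'}))$. Each limiting cluster is the support of its mass. For distinct limiting clusters,
\begin{equation}\label{formula}
\pi_{\cC,\cC'}(dz)=\lim_{k\to\infty}k\,E_z\big[e^{-kT_\cC}\big]\,\mu_{\cC'}(dz)
\end{equation}
weakly in probability, where $T_\cC$ is the hitting time of $\cC$ by Brownian motion with generator $\Delta$.
\end{theorem}

In particular, the right side of \eqref{formula} is symmetric in the two clusters, and it is carried by $\cC\cap\cC'$.

\subsection{The near-critical ensemble}
Let $\lambda\ge0$. Given $(\Phi,\Xi^\lambda)$, attach to each unordered pair of clusters an independent Poisson process $\mathcal P_{\cC,\cC'}$ on $\R^d\times(0,\infty)$ with intensity
\[
2\,\pi_{\cC,\cC'}(dz)\,dt .
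\]
For $t>0$, join $\cC$ and $\cC'$ if $\mathcal P_{\cC,\cC'}$ has a point in $\R^d\times(0,t]$. This defines a graph on $\Xi^\lambda$. For each connected component whose union is bounded, take the closure of that union and the sum of the masses. Call the resulting collection $\mathrm{Glue}_t(\Xi^\lambda)$.

\begin{theorem}\label{thm2}
Let $d\in\{3,4,5\}$, $\lambda\ge0$ and $t_1,\dots,t_m>0$. Jointly with the convergence in Theorem \ref{thm1}:
\begin{enumerate}
\item the points $(e,\dep_e)$, for $e$ pivotal for $\cC$ and $\cC'$, converge to $\mathcal P_{\cC,\cC'}$;
\item $\Xi^{\lambda-t_i}_N$ converges to $\mathrm{Glue}_{t_i}(\Xi^\lambda)$ for every $i$, and the inclusions between clusters at different heights converge to those given by the gluing.
\end{enumerate}
\end{theorem}

Since $\lambda$ may be taken as large as we wish, the level-sets converge jointly at any finite set of real heights. To our knowledge this is the first near-critical scaling limit, with all heights coupled, for percolation on a three-dimensional lattice.

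\begin{corollary}\label{cor}
The joint limit is invariant in law under all isometries of $\R^d$. It is also invariant under dilation by $r>0$, provided that heights are multiplied by $r^{-\alpha}$, masses by $r^{d/2+1}$ and pivotal measures by $r^\alpha$. The pivotal measures do not all vanish.
\end{corollary}

\begin{remark}[counting measures]
Let $1\ll t_N\ll N^\alpha/\log N$. Count the pivotal edges of depth at most $t_N$, without weights, and divide by $2t_N$. By \eqref{depth1}, Lemma \ref{arms} and Chebyshev's inequality, this measure also converges to $\pi_{\cC,\cC'}$.
\end{remark}

\begin{remark}[scope]
At a single height and without masses, the convergence is due to \cite{CDlim}. We need the masses, so we give an independent proof, whose only quantitative input is \eqref{onearm}. We do not treat the unweighted count of \emph{all} pivotal edges. Nor do we construct the limit of the minimal spanning tree, as was done in the plane in \cite{GPS3}.
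\end{remark}

\textbf{Statements about constants.} Positive constants $C,c$ may change from line to line. They depend on $d$ and on the parameters fixed in the statement being proved, but never on $N$ or on the network defined in Section \ref{prelim}.

\textbf{Organization of this paper.} Section \ref{heur} explains the ideas, and Section \ref{prelim} collects tools. Section \ref{reg} shows that clusters are thick at all their points. Section \ref{one} proves convergence at one height. Theorem \ref{thm1} is proved in Section \ref{piv}, and Theorem \ref{thm2} in Section \ref{glue}.

\section{Heuristic for the gluing rule}\label{heur}

On a pivotal edge the field is a Brownian bridge that has reached the height $\lambda$. Its depth is nearly exponential, which explains the Poisson points. Three things remain to be understood.

\emph{The formula.} Given $\cC$, the rest of the field has zero boundary values on $\cC$. The total weight in \eqref{defpi} is essentially the mass of $\cC'$ tested against the source that creates the boundary value $1$ on $\cC$. Letting this source diffuse for a time of order $1/k$ produces the density in \eqref{formula}. The resulting change is a martingale. Its quadratic variation is the conductance between $\cC$ and $\cC'$ through short Brownian excursions. About $r^{-\alpha}$ boxes of size $r$ meet both clusters, and each conducts about $r^{2\alpha}$. So scale $r$ contributes $r^\alpha$, which is summable.

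\emph{Small clusters.} A lower level-set could also use long chains of microscopic clusters. But the expected mass still to be found by an exploration is bounded by the harmonic measure of its unfinished boundary. By the same count, newly attached clusters of size $r$ carry harmonic measure of order $r^\alpha$. They can therefore be left unfinished at little cost.

\emph{The masses.} The Laplace transform of the mass of a positive cluster can be written as the mean of a functional that decreases with the connectivity of the negative set. Couple the lattice field with any candidate limit $A$ of that cluster, and cut all negative connections near $A$. The functional increases, and its mean becomes the Laplace transform for the candidate. Applied to two subsequences, this gives opposite inequalities.

\section{Preliminaries}\label{prelim}

\subsection{Networks}
Balls, distances and diameters are Euclidean. An edge of $\mathbb G_N$ has length $1/N$. An interval of length $\ell$ has conductance $N^{1-d}/\ell$, and $\phi$ is the GFF for these conductances. On an interval of conductance $c$ with end values $a,b>0$,
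\begin{equation}\label{bridge}
\PP(\text{the field has a zero in the interval})=e^{-2cab}.
\end{equation}

The \emph{walk} is Brownian motion on $\mathbb G_N$ with a clock that runs only at vertices, normalized so that its generator there is the lattice Laplacian $\Delta_N$. Capacity is normalized so that a set $S\subset B(z,r)$ is hit from distance $2r$ with probability of order $r^{2-d}\capa(S)$. For functions on $V_N$ we write $\langle f,g\rangle=N^{-d}\sum_xf(x)g(x)$ and $\phi(f)=\langle\phi,f\rangle$. Kernels act with the same normalization, and $G(f,g)=\langle f,Gg\rangle$.

A \emph{network} $D$ consists of an absorbing compact set $K\subset\mathbb G_N$ with finitely many components, together with killing rates at the vertices. Let $G_D$ be its Green's function and $\PP_D$ the law of its GFF. In the network $D\setminus A$, the closure of $A$ is absorbing too. The kernel
\[
Q_A=G_D-G_{D\setminus A}
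\]
is positive semidefinite and has nonnegative entries.

In Sections \ref{prelim}--\ref{piv}, a \emph{cluster} is a component of $\{\phi\ne0\}$ containing a vertex, and its mass is $N^{-d}\sum|\phi_x|\delta_x$. We write $y\leftrightarrow S$ if the cluster of $y$ contains a vertex of $S$. We use the following facts from \cite{Lupu}.
\begin{itemize}
\item Given $|\phi|$, the signs of the clusters are independent and fair. Hence
\begin{equation}\label{twopoint}
\E_D\sum_\cC\mu_\cC(f)\mu_\cC(g)=G_D(f,g).
\end{equation}
\item The clusters are those of a loop soup with occupation field $\phi^2/2$. So $|\phi|$ and all connections decrease when absorption or killing is added.
\item The strong Markov property holds for explored sets. In particular, given a cluster $\cC$, the rest of the field has law $\PP_{D\setminus\cC}$. We call this the \emph{restriction property}.
\end{itemize}

\subsection{Flooded sets}
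Let $v\ge0$ be boundary data on $\partial K$, let $u$ be its harmonic extension vanishing at infinity, and let $\psi=\phi+u$ with $\phi\sim\PP_D$. The \emph{flooded set} $A$ is the union of the positive clusters of $\psi$ attached to points with positive data. It is the first passage set of \cite{ALS}. We write $\mu_A$ for its mass. For example, the cluster of a vertex $x$ given $\phi_x=a>0$ is flooded from the single point $x$.

Given $A$ and the field on it, the rest of $\psi$ has law $\PP_{D\setminus A}$. Hence, for every finitely supported real $f$,
\begin{equation}\label{flood}
\E\,\mu_A(f)=\langle f,u\rangle,\qquad \E\,e^{\mu_A(f)-\frac12Q_A(f,f)}=e^{\langle f,u\rangle},
\end{equation}
and for every point $y$,
\begin{equation}\label{sign}
\PP(y\in A)=\E\operatorname{sgn}\psi_y\le\sqrt{2/\pi}\;u(y)/\sqrt{G_D(y,y)}.
\end{equation}
These identities are forms of the exploration martingale of \cite{LW,DW}. On the vertices outside $K$ we have $u=G_D\rho$, where
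\begin{equation}\label{source}
\rho(y)=N^d\sum_zc_{yz}\,v(z).
\end{equation}
Here $z$ ranges over the points of $\partial K$ joined to $y$ by an interval free of vertices and of $K$, and $c_{yz}$ is its conductance.

We shall reveal clusters in two ways. The first is to reveal the clusters of given vertices one after another. The second is to \emph{mark with} a function $F\ge0$: each vertex $y$ is marked independently with probability $1-e^{-N^{-d}F(y)|\psi_y|}$, and the marked clusters are revealed. A cluster is then unmarked with probability $e^{-\mu_\cC(F)}$. The unrevealed field carries the weights $e^{-N^{-d}F(y)|\psi_y|}$. Since $s\mapsto e^{-b|s|}$ is a mixture of the functions $e^{-\kappa s^2/2}$, we may also reveal killing rates that make this field Gaussian again.

\begin{lemma}\label{density}
In both procedures, on the event that no revealed cluster belongs to $A$, the remaining field is a GFF with data $v$ in a smaller network. On this event, the law of the revealed information has density at most one with respect to its law for zero data.
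\end{lemma}

\begin{proof}
Only the second assertion needs proof. Let $u'$ be the harmonic extension in the new network, and let $\mathcal E,\mathcal E'$ be the old and new Dirichlet forms. The revealed clusters have zero boundary values. So the data enter only through the Gaussian integral over the unrevealed region, which carries the factor $e^{-\mathcal E'(u')/2}$, and through the normalization, which carries $e^{-\mathcal E(u)/2}$. The density is their ratio, times the probability that no vertex of $K$ is marked. Finally, $\mathcal E'(u')\ge\mathcal E(u)$ by Dirichlet's principle.
\end{proof}

\subsection{Three estimates}
For distinct clusters $\cC,\cC'$ and a vertex $y$, let $\chi_y$ be $N$ times the larger of the graph distances from $y$ to $\cC$ and to $\cC'$. Put
\[
\Lambda_L(\cC,\cC')=N^{2-d}\sum_{y:\,\chi_y\le L}\chi_y^{-1}.
\]

\begin{lemma}\label{arms}
\textup{(1)} In every network, for $r>0$,
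\begin{equation}\label{weighted}
\E_D\big[|\phi_y|;\ \text{the cluster of $y$ leaves }B(y,r)\big]\le Cr^{-\alpha}.
\end{equation}
\textup{(2)} In the full graph, $\E\sum\Lambda_L(\cC,\cC')\le CN^{-\alpha}$, where the sum is over $\cC\in\cW(R,\eta)$ and all other clusters $\cC'$ of diameter at least $\eta$.
\end{lemma}

\begin{proof}
(1) By monotonicity, consider the full graph. Given $|\phi_y|=a$, the loops through $y$ form a Poisson process of excursions with intensity proportional to $a^2$. So the conditional probability of the arm is increasing and concave in $a^2$. By \eqref{onearm} it is at most $C(1+a^2N^{-2\alpha})(Nr)^{-\alpha}$. Integrate against $a$ and the law of $|\phi_y|$.

(2) By \eqref{twoarm}, a given $y$ has such a pair with $\chi_y\le\chi$ with probability at most $C\chi^{3/2}N^{-d/2-1}$. Boundedly many pairs are near $y$. Now use $\int_0^L\chi^{-1/2}d\chi<\infty$ and sum over $O(N^d)$ vertices.
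\end{proof}

\begin{lemma}[sum rule]\label{sumrule}
Let $r\ge c/N$, $L\ge1$ and $f\ge0$. For $z\in r\mathbb Z^d$ let $\omega(z)=\langle f,P_\cdot(\text{the walk hits $B(z,Lr)$ before }K)\rangle$. Then
\[
\sum_z\capa\big(K\cap B(z,Lr)\big)\,\omega(z)\le Cr^{d-2}\langle f,1\rangle .
\]
\end{lemma}

\begin{proof}
From any point of $B(z,Lr)$, the walk hits $K$ before leaving $B(z,2Lr)$ with probability at least $cr^{2-d}\capa(K\cap B(z,Lr))$. The point where it first hits $K$ lies in $B(z,2Lr)$ for boundedly many $z$.
\end{proof}

Finally, let $g$ be smooth, compactly supported and equal to one on $B_R$. Interpolate it linearly along edges. By the Cameron--Martin theorem, the law of $\phi-\lambda g$ has density
\begin{equation}\label{CM}
\exp\big(\lambda\,\phi(\Delta_Ng)+\tfrac12\lambda^2\langle g,\Delta_Ng\rangle\big)
\end{equation}
with respect to that of $\phi$. This density is bounded in every $L^p$ and converges jointly with the field. So an event that is determined in a fixed ball and has small probability still has small probability after all heights are shifted by a constant.

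\section{Regularity of clusters}\label{reg}

If $b=B(z,r)$, we write $Lb=B(z,Lr)$. The next lemma says that a cluster does not reach a ball without putting mass near it. It extends an estimate of \cite[Section 5]{CDquasi}.

\begin{lemma}\label{hit}
Let $b$ be a ball of radius $r\ge C/N$, and let $A$ be a flooded set in any network.
\begin{enumerate}
\item For $y\notin2b$, $\ \E_D[|\phi_y|;y\leftrightarrow b]\le Cr^{-\alpha}P_y(\text{the walk in $D$ hits }2b)$.
\item If the data vanish on $5b$, then for every $F\ge0$,
\[
\E\big[\one_{A\leftrightarrow b}\,e^{-\mu_A(F)}\big]\le Cr^{-\frac d2-1}\,\E\big[\mu_A(4b)\,e^{-\mu_A(F)}\big].
\]
\item If the data are at most $a$ and vanish outside $b$, then $A$ leaves $2b$ with probability at most $Car^{-\alpha}\capa(K\cap b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal the clusters of the vertices $x_1,x_2,\dots$ of $b$ in turn, and let $D_i$ be the network before step $i$. Put
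\[
g_i=\sqrt{2/\pi}\;G_{D_i}(x_i,\cdot)\big/\sqrt{G_{D_i}(x_i,x_i)},
\]
with $g_i=0$ if $x_i$ is already revealed. For zero data, $g_i(y)$ is the conditional mean of $\phi_y\operatorname{sgn}\phi_{x_i}$, hence of $|\phi_y|\one_{y\leftrightarrow x_i}$. Therefore
\[
w(y):=\E_D[|\phi_y|;y\leftrightarrow b]=\sum_i\E_D\,g_i(y).
\]
So $w$ is subharmonic for $D$ off $b$. It vanishes at infinity, and it is at most $Cr^{-\alpha}$ on the boundary of $2b$ by \eqref{weighted}. The maximum principle gives (1).

For (2), first let $F=0$. Decompose according to the first $x_i$ that lies in $A$. By \eqref{sign}, Lemma \ref{density} and (1),
\[
\PP(A\leftrightarrow b)\le\sum_i\E_D\langle\rho,g_i\rangle=\langle\rho,w\rangle\le Cr^{-\alpha}\langle\rho,P_\cdot(\text{hit }2b)\rangle .
\]
Let $u'\le u$ be the potential of $\rho$ when the vertices of $2b$ are absorbing. Extended by zero, it satisfies $\Delta_Nu'\ge0$ on $4b$. The last bracket is the flux of $u'$ into $2b$. Take a smooth cutoff $\zeta$ equal to one on $2b$ and supported in $3b$. The flux is at most
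\[
\langle\zeta,\Delta_Nu'\rangle=\langle\Delta_N\zeta,u'\rangle\le Cr^{-2}\langle\one_{4b},u\rangle .
\]
By \eqref{flood} this proves (2) for $F=0$. For general $F$, mark with $F$ and apply this case in the revealed network, on the event that $A$ is unmarked.

For (3), cover the boundary of $2b$ by boundedly many balls of radius $r/10$. Near them $u\le Car^{2-d}\capa(K\cap b)$, and (2) applies.
\end{proof}

We call $A$ \emph{$(\epsilon,\delta)$-regular at $y$} if both of the following hold:
\begin{enumerate}
\item[(R1)] $\mu_A(B(y,\epsilon))\ge\delta$;
\item[(R2)] from every point of $B(y,\delta)$, the walk on the full graph hits $A$ before leaving $B(y,\epsilon)$ with probability at least $1-\epsilon$.
\end{enumerate}

\begin{lemma}\label{regular}
For $0<\epsilon\le r\le1$ there is $\delta>0$ with the following property for all large $N$. If the data vanish on $B(z,10r)$ and $\bar u=\langle\one_{B(z,10r)},u\rangle$, then
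\[
\PP\big(A\text{ fails to be $(\epsilon,\delta)$-regular at some point of }A\cap B(z,r)\big)\le\epsilon\bar u .
\]
\end{lemma}

\begin{proof}
We may assume $\bar u\le1/\epsilon$. By subharmonicity, $u\le C\bar u$ on $B(z,8r)$. Fix $y\in B(z,2r)$, $s_0\le r$ and $\theta>0$. Put $s_j=4^{-j}s_0$, $b_j=B(y,s_j)$ and
\[
F_n=\theta\sum_{j<n}s_j^{-\frac d2-1}\one_{b_j},\qquad p_n=\E\big[\one_{A\leftrightarrow b_n}e^{-\mu_A(F_n)}\big].
\]
Lemma \ref{hit}(2) gives $p_0\le C\bar u$. Together with $xe^{-\theta x}\le\theta^{-1}\one_{x>0}$, it also gives $p_n\le(C_1/\theta)p_{n-1}$, where $C_1$ depends only on $d$. Thus
\begin{equation}\label{pn}
p_n\le C(C_1/\theta)^n\bar u .
\end{equation}
Taking $n=1$, $s_0=\epsilon/2$ and $\theta$ large, and covering $B(z,r)$ by balls $b_1$, we obtain (R1).

For (R2), call $j$ \emph{thick} if $\capa(A\cap B(y,s_j/\gamma))\ge\gamma s_j^{d-2}$, where $\gamma$ is small. Put
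\[
q_{ij}=(s_is_j)^{-\frac d2-1}Q_A(\one_{b_i},\one_{b_j}).
\]
Bounding $Q_A$ by the Green's function gives $q_{ij}\le C4^{-\alpha|i-j|}$. If $j$ is not thick, then $q_{jj}\le C\gamma$. Indeed, a walk started uniformly in $b_j$ hits $A\cap B(y,s_j/\gamma)$ with probability at most $C\gamma$, and outside that ball $G\one_{b_j}\le C\gamma s_j^2$. If no $j<n$ is thick, Cauchy--Schwarz gives $q_{ij}\le C\gamma$ for all $i,j<n$, and hence
\[
Q_A(F_n,F_n)\le C\theta^2\sqrt\gamma\,n .
\]
The constants in this paragraph depend only on $d$. Given $\theta$, choose $\gamma$ so that the right side is at most $n$.

By \eqref{flood} applied to $\pm F_n$,
\[
\E\big[\sinh(\mu_A(F_n))\,e^{-Q_A(F_n,F_n)/2}\big]=\sinh\langle F_n,u\rangle\le C(\theta)\bar u .
\]
Splitting according to whether $\mu_A(F_n)\le Mn$, we get
\[
\PP(A\leftrightarrow b_n,\text{ no $j<n$ is thick})\le e^{Mn}p_n+\frac{C(\theta)e^{n/2}\bar u}{\sinh(Mn)}\le C4^{-(d+1)n}\bar u ,
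\]
after choosing first $M$ and then $\theta$ large in terms of $d$.

Take a union bound over a net of $C(s_0)4^{dn}$ centers $y$. Outside an event of probability $C(s_0)4^{-n}\bar u$, each point of $A\cap B(z,r)$ is within $2s_n$ of a center with a thick scale $j<n$. From anywhere in $B(y,s_j/\gamma)$, the walk then hits $A$ before leaving $B(y,2s_j/\gamma)$ with probability at least $c>0$. Repeat this in $m$ successive, well separated ranges of scales below $\gamma\epsilon/4$, where $(1-c)^m\le\epsilon$. Taking $n$ large in each range proves (R2).
\end{proof}

\begin{corollary}\label{tight}
The following hold uniformly over networks and large $N$.
\begin{enumerate}
\item The number of clusters of diameter at least $\eta$ meeting $B_R$ has $k$-th factorial moment at most $C(R,\eta)^k$.
\item The expected number of clusters that meet $B_R$ and leave $B_{R'}$ is at most $C(R)(R')^{-\alpha}$.
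\item For each $\epsilon$ there is $\delta$ such that the expected number of clusters in $\cW(R,\eta)$ that are not $(\epsilon,\delta)$-regular at all their points is at most $\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
Reveal in turn the clusters of the vertices $x_i$ in a finite set $S$. Given the earlier clusters and $\phi_{x_i}$, the $i$-th cluster is, up to sign, flooded from $x_i$ with some mean $u_i$. By \eqref{weighted},
\[
\sum_i\E u_i(y)=\E_D[|\phi_y|;y\leftrightarrow S]\le C\dist(y,S)^{-\alpha}.
\]
The bounds in Lemmas \ref{hit}(2) and \ref{regular} are linear in $u$, so they can be summed over $i$. For (1) with $k=1$ and for (3), cover $B_R$ by balls $B(z,\eta/100)$ and let $S$ be the lattice boundary of $B(z,\eta/4)$. For (2), let $S$ be the lattice boundary of $B_{R'}$. Higher factorial moments follow from the restriction property.
\end{proof}

\section{Convergence at one height}\label{one}

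We say that $K_N\to\cK$ \emph{regularly} if $K_N\to\cK$ in the Hausdorff sense (the empty set is allowed) and, for each $\epsilon$, there is $\delta$ such that (R2) holds at every point of $K_N$ for large $N$. Let $D_N$ be the network with absorbing set $K_N$ and no killing, and let $\cD=\R^d\setminus\cK$.

A walk that comes close to $K_N$ hits it soon afterwards. So, by the invariance principle, the walk stopped on $K_N$ converges to Brownian motion stopped on $\cK$, uniformly in the starting point. In particular, $G_{D_N}f\to G_\cD f$ uniformly for continuous compactly supported $f$.

\begin{proposition}\label{ensemble}
If $K_N\to\cK$ regularly, the point process of clusters under $\PP_{D_N}$ converges in law. The limit depends only on $\cK$, and each of its clusters is the support of its mass.
\end{proposition}

\subsection{A comparison inequality}
Fix $x\in\cD$, vertices $x_N\to x$ and $M>0$. Let $\psi_N$ be the field conditioned to equal $MG_{D_N}(x_N,x_N)$ at $x_N$, and let $A_N$ be the cluster of $x_N$. As a random distribution, $\psi_N$ converges in law to
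\[
\Psi=\Phi_\cD+MG_\cD(x,\cdot),
\]
where $\Phi_\cD$ is the GFF in $\cD$.

A \emph{solution} is a random pair $(A,\mu)$, with $A\ni x$ compact and $\mu$ a finite measure on $A$, such that $\mu+\Phi'$ has the law of $\Psi$. Here $\Phi'$ is, given $(A,\mu)$, the GFF in $\cD\setminus A$.

The pairs $(\overline{A_N},\mu_{A_N})$ are tight by \eqref{flood} and Lemma \ref{hit}. Every subsequential limit is a solution. Indeed, Lemma \ref{regular} applies away from $x$, and a walk from a typical point is unlikely to come near $x$. So $G_{D_N\setminus A_N}(f,f)$ converges jointly to $G_{\cD\setminus A}(f,f)$.

\begin{lemma}\label{compare}
For every solution and every smooth, compactly supported $f\ge0$,
\[
\limsup_N\E\,e^{-\mu_{A_N}(f)}\le\E\,e^{-\mu(f)}.
\]
Consequently $\E\,e^{-\mu_{A_N}(f)}$ converges to the minimum of $\E\,e^{-\mu(f)}$ over all solutions.
\end{lemma}

\begin{proof}
\emph{Step 1: a decreasing functional.} Let $\vartheta(s)=s-\log(2-e^{-s})$. Then $\vartheta(0)=\vartheta'(0)=0$ and $0<\vartheta''\le2$. So both $\vartheta(s)$ and $s^2-\vartheta(s)$ are increasing and superadditive on $[0,\infty)$. Moreover,
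\begin{equation}\label{fair}
\tfrac12e^{-s}+\tfrac12e^{s-\vartheta(s)}=1 .
\end{equation}
For an open set $O$ and a field $\psi$ on $\mathbb G_N$, put
\[
Y^O(\psi)=\exp\Big(-\sum_\cC\vartheta(\mu_\cC(f))\Big),
\]
where $\cC$ ranges over the components of $\{\psi<0\}\cap O$. By superadditivity, $Y^O$ decreases as $O$ grows. The clusters of $\psi_N$ other than $A_N$ have independent fair signs, so \eqref{fair} gives
\begin{equation}\label{Wid}
\E\,e^{-\mu_{A_N}(f)}=\E\big[e^{-\psi_N(f)}Y^{\R^d}(\psi_N)\big].
\end{equation}

\emph{Step 2: an estimate in a subdomain.} Below, $O\Subset O'\Subset U\Subset\cD\setminus\{x\}$ are interiors of finite unions of closed dyadic cubes. Decompose $\psi_N=\phi^U+H_N$, where $\phi^U$ is the lattice GFF in $U$, and $H_N$ is independent of it and harmonic in $U$. As in \eqref{Wid},
\[
\E\big[e^{-\phi^U(f)}Y^U(\phi^U)\big]=1 .
\]
By the loop soup, the components in $O$ of the clusters of $\phi^U$ dominate the clusters of the GFF in $O$. So \eqref{twopoint} and the superadditivity of $s^2-\vartheta(s)$ give
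\[
\E\big[Y^O(\phi^U)-Y^U(\phi^U)\big]\le G_U(f,f)-G_O(f,f)+o(1).
\]
Next let $\zeta$ be a smooth cutoff equal to one near $\overline O$ and compactly supported in $O'$. Then $Y^O(\psi_N)=Y^O(\phi^U+\zeta H_N)$. By interior estimates for harmonic functions, the energy of $\zeta H_N$ is at most $C\|H_N\|^2$, where $\|\cdot\|$ is the $L^1$ norm on $O'$. The Cameron--Martin theorem and Cauchy--Schwarz now yield
\begin{equation}\label{localbd}
\begin{split}
\E\big[e^{-\phi^U(f)}Y^O(\psi_N)\mid H_N\big]\le1&+C(f)\sqrt{G_U(f,f)-G_O(f,f)}\\
&+C(f,O,O')\min(1,\|H_N\|)+o(1).
\end{split}
\end{equation}
The constants do not depend on $U$.

\emph{Step 3: coupling with the solution.} Pass to a subsequence that realizes the limsup and along which $\psi_N$ and all the $Y^O(\psi_N)$ converge jointly, to $\Psi$ and $Y^O$. By \eqref{Wid}, the limsup is at most $\E[e^{-\Psi(f)}\inf_OY^O]$. Write $\Psi=\Phi^U+H$ for the Markov decomposition in $U$. Then \eqref{localbd} passes to the limit and bounds $\E[e^{-\Phi^U(f)}Y^O\mid H]$.

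Realize the solution so that $\Psi=\mu+\Phi'$, with $(A,\mu)$ conditionally independent of the $Y^O$ given $\Psi$. This is the usual coupling of local sets \cite{SS}. Condition on $(A,\mu)$ and suppose that $\overline U\cap A=\emptyset$. The Markov property of $\Phi'$ shows that $\Phi^U$ has its unconditioned law and is independent of $H$. Also $\Phi'=\Phi^U+H-\mu$. Hence
\[
\E\big[e^{-\Phi'(f)}Y^O\mid A,\mu,H\big]=e^{-(H-\mu)(f)}\,\E\big[e^{-\Phi^U(f)}Y^O\mid H\big].
\]
Given $(A,\mu)$, the field $H-\mu$ is centered Gaussian with covariance $G_{\cD\setminus A}-G_U$, and it equals $H$ on $U$.

Let $U\uparrow\cD\setminus A$ with $O$ and $O'$ fixed. Then $\|H\|\to0$ and $e^{-(H-\mu)(f)}\to1$ in conditional $L^2$. Next let $O\uparrow\cD\setminus A$, so that $G_O(f,f)\uparrow G_{\cD\setminus A}(f,f)$. By \eqref{localbd},
\[
\E\big[e^{-\Phi'(f)}\inf_OY^O\mid A,\mu\big]\le1 .
\]
Multiply by $e^{-\mu(f)}$ and take expectations to obtain the inequality. For the last assertion, apply it to a solution obtained along a subsequence that realizes the liminf.
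\end{proof}

\subsection{Proof of Proposition \ref{ensemble}}
We first pass from the conditioned cluster to an ordinary one. Write $\cC(x_N)$ for the cluster of $x_N$. Put $\Gamma=G_{D_N}(x_N,x_N)\asymp N^{2\alpha}$, $h=G_{D_N}f(x_N)/\Gamma$ and
\[
\ell(a)=\E_{D_N}\big[1-e^{-\mu_{\cC(x_N)}(f)}\mid\phi_{x_N}=a\big],\qquad a>0 .
\]
We claim that there is $\beta$, independent of $a$, such that
\begin{equation}\label{linear}
0\le\beta-\ell(a)/a\le ah^2 .
\end{equation}
Use $1-e^{-m}=\int_0^1me^{-sm}\,ds$, and mark with $sf$. If the cluster is unmarked, the conditional mean of its mass tested against $f$ is $ah_s$. Here $h_s\le h$ is the integral against $f$ of the probability of hitting $x_N$ in the revealed network. By Lemma \ref{density},
\[
\ell(a)/a=\int_0^1\E_0[Z_{a,s}h_s]\,ds,
\]
where $\E_0$ refers to zero data at $x_N$ and $0\le Z_{a,s}\le1$. Moreover, $\E_0[1-Z_{a,s}]$ is the probability that the cluster is marked, which is at most $ah$. So $\beta=\int_0^1\E_0h_s\,ds$ satisfies \eqref{linear}.

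Apply \eqref{linear} with $a=|\phi_{x_N}|$, and again with $a=M\Gamma$. This gives
\[
\E_{D_N}\big[|\phi_{x_N}|\,(1-e^{-\mu_{\cC(x_N)}(f)})\big]=\frac{1-\E\,e^{-\mu_{A_N}(f)}}{M}+O(M)+O(N^{-\alpha}).
\]
Let $N\to\infty$, using Lemma \ref{compare}, and then $M\to0$. The left side converges to a quantity that depends only on $\cK$, $x$ and $f$. It is bounded by $G_{D_N}f(x_N)$, so it tends to zero if $x\in\cK$. Let $\mathcal I_N$ be the intensity measure of the clusters. Integrating in $x$ against a test function $g\ge0$ shows that
\begin{equation}\label{laplace}
\int\mu(g)\,(1-e^{-\mu(f)})\,d\mathcal I_N
\end{equation}
converges.

By Corollary \ref{tight} and \eqref{twopoint}, $\mathcal I_N$ is tight on each window. In every subsequential limit, the set is the support of the mass, by (R1). Clusters of diameter at most $\eta$ contribute $O(\eta^2)$ to \eqref{laplace}, because only pairs of vertices within distance $\eta$ contribute in \eqref{twopoint}. Clusters of diameter at least $R$ contribute $O(R^{-\alpha})$, by \eqref{weighted}. The rest is uniformly integrable by \eqref{twopoint}. So the limits of \eqref{laplace} determine the limit of $\mathcal I_N$, and it depends only on $\cK$.

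Now consider factorial moment measures, tested against functions $F_1,\dots,F_k$ supported in a window. By the restriction property,
\[
m^{(k)}_{D_N}(F_1,\dots,F_k)=\int F_1(\cC)\,m^{(k-1)}_{D_N\setminus\cC}(F_2,\dots,F_k)\,d\mathcal I_N(\cC).
\]
By Corollary \ref{tight}(3) and Skorokhod's representation, we may assume along subsequences that $K_N\cup\overline\cC$ converges regularly, almost everywhere. By induction on $k$ and bounded convergence, $m^{(k)}_{D_N}$ converges to a limit depending only on $\cK$. The bounds in Corollary \ref{tight}(1) show that these limits determine the law. \qed

\subsection{The field and other heights}\label{other}
Take $K_N=\emptyset$. The signs are independent fair marks, and $\phi(f)$ is the signed sum of the masses $\mu_\cC(f)$, as in the planar decomposition of \cite{ALS2}. Clusters of diameter at most $\eta$ contribute variance $O(\eta^2)$, and very large clusters are rare. So the signed clusters converge jointly with the field.

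The $\lambda$-clusters contained in $B_R$ are the positive clusters of $\phi-\lambda g$ contained in $B_R$, if $g=1$ on $B_{R+1}$. By \eqref{CM}, $(\phi,\Xi_N^\lambda)$ converges for every $\lambda$. The regularity of the clusters and the bounds on the moments of their number carry over to every height.

\section{Convergence of pivotal measures}\label{piv}

By \eqref{CM}, it suffices to prove Theorem \ref{thm1} for $\lambda=0$. Fix a window $\cW=\cW(R,\eta)$ and a bounded, uniformly continuous function $v\ge0$. On $\mathbb G_N$ we replace $v$ on each edge by its value at the midpoint.

Given a cluster $\cC$, let $D$ be the network with $K=\overline\cC$, and let $\rho$ be the source \eqref{source} of the data $v$. Let $X$ be the walk and $T$ its hitting time of $K$. Define
\[
e_k(y)=E_y\big[e^{-kT}v(X_T)\big],\qquad\rho_k=ke_k .
\]
The resolvent identity gives $G_D(\rho-\rho_k)=e_k$ on the vertices outside $K$.

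\subsection{Moving the source away from the boundary}

\begin{lemma}\label{move}
As $N\to\infty$ and then $k\to\infty$, the maximum of $|\mu_{\cC'}(\rho)-\mu_{\cC'}(\rho_k)|$ over distinct $\cC,\cC'\in\cW$ tends to zero in probability.
\end{lemma}

\begin{proof}
\emph{Step 1: a weight for $\cC'$.} For $\epsilon>0$ let $f$ be the indicator of $\{y\in B_R:\dist(y,K)\ge2\epsilon\}$. By \eqref{twopoint},
\[
\E_D\sum_{\cC'}\mu_{\cC'}(\one_{B_R}-f)\,\mu_{\cC'}(B_R)=G_D(\one_{B_R}-f,\one_{B_R}).
\]
This is small when $\epsilon$ is small, by (R2) for $\cC$. Together with (R1), it shows that $\mu_{\cC'}(f)$ is bounded below for all pairs in $\cW$, with probability as close to one as we wish.

So fix $\epsilon$. Pairs at distance more than $\epsilon$ cause no difficulty, since there $\mu_{\cC'}(\rho)=0$ and $\rho_k\to0$ uniformly on $\cC'$. It suffices to prove convergence in measure under
\[
\mathbb M(\cdot)=\E\sum_{\cC\in\cW}\ \sum_{\cC'\ne\cC}\mu_{\cC'}(f)\,\one\{\dist(\cC,\cC')\le\epsilon\}\,\one\{(\cC,\cC')\in\cdot\}.
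\]
Here $\cC'$ ranges over all clusters. Those that contribute have diameter at least $\epsilon$, so $\mathbb M$ has bounded total mass by \eqref{weighted}.

\emph{Step 2: excursions.} Put $g=\rho-\rho_k$. Start the walk at $y$ with weight $c_{yz}$, for each pair in \eqref{source}, and keep only paths that return to $K$. Stop each path at its last visit to a vertex, and call its duration $\sigma$. This defines a reversible measure $\mathbf n$ on paths.

The quantity $Q_{\cC'}(\rho,\rho)$ is the $\mathbf n$-measure of the paths that hit $\cC'$, weighted by the values of $v$ at both ends. Replacing one $\rho$ by $\rho_k$ removes from that end of the path an independent exponential time of rate $k$. Call these times $\tau,\tau'$. Let $I_{[a,b]}$ be the indicator that the path hits $\cC'$ during $[a,b]$, equal to zero if $a>b$. The integrand for $Q_{\cC'}(g,g)$ is then
\[
I_{[0,\sigma]}-I_{[\tau,\sigma]}-I_{[0,\sigma-\tau']}+I_{[\tau,\sigma-\tau']}.
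\]
It is nonpositive if $\tau+\tau'<\sigma$, and at most $I_{[0,\sigma]}$ otherwise. Hence
\begin{equation}\label{short}
Q_{\cC'}(g,g)\le C\int P(\tau+\tau'\ge\sigma)\,I_{[0,\sigma]}\,d\mathbf n .
\end{equation}

We split the paths by diameter. Fix $r_0\le\epsilon/100$ and a large constant $L$. By Rayleigh monotonicity, for a ball $b$ of radius $r\ge C/N$, the paths that start from $K\cap b$ and leave $2b$ have $\mathbf n$-measure at most $C\capa(K\cap b)$.

\emph{Diameter above $r_0$.} The paths that travel a distance $r_0/4$ have bounded total measure. They must then travel another $r_0/4$ within time $\tau+\tau'$. So their contribution to \eqref{short} tends to zero as $k\to\infty$, uniformly in $N$.

\emph{Diameter in $[r,2r]$, with $L/N\le r\le r_0$.} Cover $K$ by balls $B(z,r/10)$ centered on a grid of mesh $cr$. Such a path from $B(z,r/10)$ can hit $\cC'$ only if $\cC'\leftrightarrow B(z,4r)$. By Lemmas \ref{hit}(1) and \ref{sumrule}, the contribution has $\mathbb M$-integral at most
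\[
C\,\E\sum_{\cC\in\cW}\sum_z\capa\big(K\cap B(z,r/10)\big)\,r^{-\alpha}\big\langle f,P_\cdot(\text{hit }B(z,8r)\text{ before }K)\big\rangle\le Cr^{\alpha}.
\]
The sum over dyadic $r$ is at most $Cr_0^\alpha$.

\emph{Diameter below $L/N$.} From its first vertex $y$, such a path must cross a full edge or hit $\cC'$ before returning to $K$. By the series law, these paths have measure at most $CN^{2-d}/\min(\chi_y,1)$, and $\chi_y\le CL$. Their total is at most $C\Lambda_{CL}(\cC,\cC')$. This tends to zero in $\mathbb M$-measure, by Lemma \ref{arms}(2) and Cauchy--Schwarz with \eqref{twopoint}.

Since $r_0$ is arbitrary, $Q_{\cC'}(g,g)\to0$ in $\mathbb M$-measure.

\emph{Step 3: from $Q$ to the mass.} Let $\zeta$ be a smooth cutoff equal to one within $\epsilon/4$ of $K$ and to zero beyond $\epsilon/2$. Define $g'$ by $G_Dg'=\zeta e_k$. Away from $K$, the function $e_k$ solves $\Delta_Ne_k=ke_k$ and is at most $Ce^{-c\sqrt k\dist(\cdot,K)}$, for $N$ large in terms of $k$. By interior gradient estimates, $g-g'$ tends to zero in $L^1$ and in $L^\infty$. So $\mu_{\cC'}(g-g')\to0$ and $Q_{\cC'}(g',g')\to0$ in $\mathbb M$-measure.

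If $f(x)>0$, then $G_Dg'(x)=0$, so $\phi(g')$ is independent of $\phi_x$. Conditioning on the cluster $\cC'$ of $x$ gives
\[
\E_D\Big[|\phi_x|\,\big(\cosh(\mu_{\cC'}(g'))\,e^{-\frac12Q_{\cC'}(g',g')}-1\big)\Big]=0 .
\]
The integrand vanishes if $\cC'$ is farther than $\epsilon$ from $K$. Summing over $x$ and $\cC$, we get
\[
\int\big(\cosh\mu_{\cC'}(g')-1\big)\,e^{-\frac12Q_{\cC'}(g',g')}\,d\mathbb M=\int\big(1-e^{-\frac12Q_{\cC'}(g',g')}\big)\,d\mathbb M\longrightarrow0 .
\]
Hence $\mu_{\cC'}(g')\to0$ in $\mathbb M$-measure, and so does $\mu_{\cC'}(g)$.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}(1)}
For fixed $k$, regular convergence of $\cC$ implies uniform convergence of $e_k$. So $\mu_{\cC'}(\rho_k)$ converges, jointly with the clusters, to its continuum analogue. By Lemma \ref{move}, these continuum quantities are Cauchy in probability as $k\to\infty$. Call their limit $\pi_{\cC,\cC'}(v)$. It is a function of the two limiting clusters, and $\mu_{\cC'}(\rho)$ converges to it jointly with them.

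It remains to compare $\mu_{\cC'}(\rho)$ with $\pi^N_{\cC,\cC'}(v)$. Let $\mathcal V$ be the $\sigma$-field generated by the values at the vertices and by the set of edges without a zero. Given $\mathcal V$, the depths are independent. By \eqref{bridge}, for a pivotal edge $e=\{x,y\}$ between positive clusters,
\begin{equation}\label{depth1}
\PP(\dep_e>t\mid\mathcal V)=\exp\big(-2N^{2-d}\,t\,(\phi_x+\phi_y+t)\big).
\end{equation}
Condition also on the set $\cC\ni x$, and let $z$ be its boundary point on $e$. The depths are still independent, and
\begin{equation}\label{depth2}
\PP(\dep_e>t\mid\mathcal V,\cC)=\exp\big(-2c_{yz}\,t\,(\phi_y+t)\big).
\end{equation}
In both formulas, the terms in $t^2$ sum over pivotal edges to $o(1)$ in probability, by Lemma \ref{arms}(2). Compute in both ways the probability that $\dep_e>v(e)$ for all pivotal $e$. This gives
\[
e^{-2\pi^N_{\cC,\cC'}(v)}=\E\big[e^{-2\mu_{\cC'}(\rho)}\mid\mathcal V\big]+o(1).
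\]
Now $\mu_{\cC'}(\rho)$ is approximated in probability by continuous functions of the two clusters, and these are $\mathcal V$-measurable up to $o(1)$. Therefore $\pi^N_{\cC,\cC'}(v)-\mu_{\cC'}(\rho)\to0$ in probability.

Taking $v=1$ gives tightness of the measures $\pi^N_{\cC,\cC'}$, and a countable dense family of $v$ identifies their limits. For any $\theta>0$, uniform continuity of $v$ gives, in the continuum,
\[
\big|e_k(z)-v(z)E_z[e^{-kT_\cC}]\big|\le\theta E_z[e^{-kT_\cC}]+Ce^{-c(\theta)\sqrt k}.
\]
This yields \eqref{formula} and completes the proof of Theorem \ref{thm1}.

With high probability, all weights $N^{2-d}(\phi_x+\phi_y)$ in $B_R$ are at most $N^{-\alpha}\log N$. So \eqref{depth1}, which holds at every height with $\phi-\lambda$ in place of $\phi$, and the Poisson limit theorem give Theorem \ref{thm2}(1). \qed

\section{Reconstruction of the lower level-sets}\label{glue}

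Fix $\lambda\ge0$ and $t>0$. Components of $\{\phi>\lambda\}$ will be called \emph{high}, and those of $\{\phi>\lambda-t\}$ \emph{low}. A \emph{link} between two high clusters is a pivotal edge of depth less than $t$. For a high cluster $\cC$, let $A(\cC)$ be the low cluster containing it. Let $\mathcal N_{k,\eta'}(\cC)$ consist of the high clusters reached from $\cC$ by at most $k$ links, using only clusters of diameter at least $\eta'$.

\begin{proposition}\label{stable}
For all $R,\eta,\epsilon>0$ there are $k$ and $\eta'\in(0,1)$ such that, for large $N$, the following hold with probability at least $1-\epsilon$.
\begin{enumerate}
\item Every low cluster in $\cW(R,\eta)$ contains a high cluster of diameter at least $\eta'$.
\item For every high $\cC\in\cW(R,\eta)$, either some member of $\mathcal N_{k,\eta'}(\cC)$ leaves $B_R$, or $A(\cC)\subset B_{R+1}$ and
\[
\Big\|\mu_{A(\cC)}-\sum_{\cC'\in\mathcal N_{k,\eta'}(\cC)}\mu_{\cC'}\Big\|_{\mathrm{TV}}\le\epsilon .
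\]
\end{enumerate}
\end{proposition}

Both events are determined in $B_{R+2}$. By \eqref{CM} we may therefore shift the heights, and we assume from now on that the low height is $0$ and the high one is $t$.

\subsection{Two negligible contributions}

\begin{lemma}\label{neglect}
Fix $R$ and $\eta$.
\begin{enumerate}
\item Consider the vertices of $B_R$ whose low cluster has diameter at least $\eta$ but which lie in no high cluster of diameter at least $\eta'$. For $\eta'\le\eta/100$, their expected low mass is at most $C((\eta')^\alpha+N^{-\alpha})$.
\item With probability tending to one, no path of length at most $1/(2N)$ in $\{\phi>0\}$ joins two distinct high clusters of $\cW(R,\eta)$ through a vertex outside both.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Vertices with $\phi_x\le t$ contribute $O(N^{-\alpha})$ by \eqref{onearm}. If $\phi_x>t$, reveal the high cluster of $x$, and let $r<\eta'$ be its diameter. The rest of the low cluster is flooded with data $t$. By Lemma \ref{hit}(3), it reaches distance $\eta/3$ with probability at most $C(r+1/N)^{d-2}$. By \eqref{weighted}, each dyadic $r\ge1/N$ thus contributes at most $Cr^{d-2-\alpha}=Cr^\alpha$. Smaller $r$ contribute $O(N^{-\alpha})$.

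(2) Shift the heights to $0$ and $-t$, and condition on the two clusters. Let $c_1\ge c_2$ be the conductances of the two intervals from the vertex $y$ to the clusters. Then $\phi_y$ is centered with variance at most $1/c_1$. Put $\xi=t+|\phi_y|$. By \eqref{bridge}, both intervals stay above $-t$ with probability at most
\[
\E\big[\min(1,2c_1t\xi)\cdot2c_2t\xi\big]\le Ct^2c_2 ,
\]
as one sees by treating $c_1\ge t^{-2}$ and $c_1<t^{-2}$ separately. Since $c_2\le N^{2-d}/\chi_y$, Lemma \ref{arms}(2) completes the proof.
\end{proof}

\subsection{Exploration by generations}
Start from a high cluster $\cC$. Let $K_0=\overline\cC$, and declare its boundary points \emph{active}. Given $K_j$ and its active points, proceed as follows.
\begin{enumerate}
\item[(i)] For each active point, reveal its \emph{layer}: all points reached from it by a path of length at most $1/(2N)$ that lies in $\{\phi>0\}$ and does not otherwise meet $K_j$.
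\item[(ii)] Reveal the high clusters that meet a layer. Let $K_{j+1}$ be the closure of everything revealed so far.
\item[(iii)] The new high clusters of diameter at least $\eta'$ form \emph{generation $j+1$}. The points of $\partial K_{j+1}$ on their closures become active. All other points of $\partial K_{j+1}$ with positive value are \emph{frozen} and are never activated.
\end{enumerate}
Let $\mathcal F_j$ be the revealed information. The set $K_j$ is connected, and the values on $\partial K_j$ lie in $[0,t]$. Given $\mathcal F_j$, the rest of $A(\cC)$ is flooded from these values.

Fix $R'>R$ and put $f=\one_{B_{R'}}$. For $S\subset\partial K_j$, let $\omega_j(S)$ be the integral against $f$, over starting points outside $K_j$, of the probability that the walk first hits $K_j$ in $S$. By \eqref{flood},
\begin{equation}\label{remain}
\E\big[\mu_{A(\cC)}(B_{R'}\setminus K_j)\mid\mathcal F_j\big]\le t\,\omega_j(\text{active and frozen points}).
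\end{equation}

\begin{lemma}\label{step}
For $s\le1$, let $S_{j+1}(s)$ consist of the new points of $\partial K_{j+1}$ with positive value, except those on high clusters of diameter at least $s$. Then
\[
\E\big[\omega_{j+1}(S_{j+1}(s))\mid\mathcal F_j\big]\le C(s^\alpha+N^{-\alpha}),
\]
where $C$ depends only on $d$, $t$ and $R'$.
\end{lemma}

\begin{proof}
Let $D$ be the network with absorbing set $K_j$. Given $\mathcal F_j$, we have $\phi=\phi'+H$ outside $K_j$, with $\phi'\sim\PP_D$ and $0\le H\le t$. Let $L$ be a large constant.

First consider new high clusters with diameter in $[r,2r)$, where $L/N\le r\le s$. Take balls $b=B(z,r/10)$ on a grid of mesh $cr$, so that the balls $\frac12b$ cover $\R^d$. Let $E_b$ be the event that such a cluster meets the layer of an active point in $\frac12b$.

On $E_b$ there is a path from that point to the outside of $2b$. It first stays in the layer, where $\phi'>-t$, and then in the high cluster, where $\phi'>0$. From any point of the layer, the walk is absorbed in $K_j\cap b$ with probability at least some $c_0(d)>0$. Let $u$ be harmonic in $D$ with data $t/c_0$ on $\partial K_j\cap b$ and zero data elsewhere. Then $u\ge t$ on the layer, so $\phi'+u>0$ along the whole path. Lemma \ref{hit}(3) gives
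\[
\PP(E_b\mid\mathcal F_j)\le Cr^{-\alpha}\capa(K_j\cap b).
\]
The clusters in question lie in $B(z,3r)$. A walk can hit them first only if it hits $B(z,3r)$ before $K_j$. By Lemma \ref{sumrule}, their total expected harmonic measure is at most $Cr^{-\alpha}r^{d-2}=Cr^\alpha$. Sum over dyadic $r$.

Every remaining point of $S_{j+1}(s)$ lies within distance $C/N$ of an active point whose layer contains a path of full length $1/(2N)$. Such a path has at most one vertex. So it contains a vertex-free interval of length $1/(4N)$ outside $K_j$. The midpoint $y$ of this interval satisfies $G_D(y,y)\ge cN^{2\alpha}$, and there are boundedly many choices of $y$ for each active point. By \eqref{sign}, the layer has full length with probability at most $CN^{-\alpha}$.

Each edge contains at most two points of $\partial K_j$, and a point has capacity of order $N^{2-d}$. So Lemma \ref{sumrule} at scale $1/N$ bounds the remaining contribution by $CN^{-\alpha}$.
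\end{proof}

\subsection{Proof of Proposition \ref{stable}}
By (R1), the masses of the low clusters in $\cW(R,\eta)$ are bounded below with high probability. So (1) follows from Lemma \ref{neglect}(1).

For (2), work under the measure $\E\sum_\cC$, where the sum is over high clusters in $\cW(R,\eta)$. Its total mass is bounded. By Corollary \ref{tight} and Section \ref{other}, we can choose $R'$ so that the event $A(\cC)\not\subset B_{R'}$ has arbitrarily small measure.

Fix $s>0$. A high cluster belongs to at most one generation, and the number of high clusters in $\cW(R',s)$ has bounded integral. So, given $k$, there is a deterministic $j\in\{1,\dots,k\}$ such that the event
\[
\{A(\cC)\subset B_{R'}\text{ and generation $j$ contains a cluster of diameter at least }s\}
\]
has measure at most $C(s,R')/k$.

Suppose that generation $j$ contains no such cluster, an event in $\mathcal F_j$. Then every active point of $K_j$ lies in $S_j(s)$. Every frozen point lies in $S_i(\eta')$ for some $i\le j$, and the harmonic measure of a given set only decreases as the exploration proceeds. By \eqref{remain} and Lemma \ref{step}, the integral of $\mu_{A(\cC)}(B_{R'}\setminus K_j)$ over this event is at most
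\[
C\big(s^\alpha+k(\eta')^\alpha+kN^{-\alpha}\big).
\]
Choose $s$ small, then $k$ large, then $\eta'$ small. For large $N$, the mass of $A(\cC)$ outside $K_j$ is then as small as we wish, outside an event of arbitrarily small measure.

It remains to account for the mass inside $K_j$. Each cluster of a generation is joined to one of the previous generation by a path of length at most $1/(2N)$ in $\{\phi>0\}$. By Lemma \ref{neglect}(2), with high probability this path has no vertex outside the two clusters. The two clusters are then joined by a link. So all revealed high clusters of diameter at least $\eta'$ belong to $\mathcal N_{k,\eta'}(\cC)$.

The other vertices of $K_j$ carry small mass, by Lemma \ref{neglect}(1). On the members of $\mathcal N_{k,\eta'}(\cC)$, the low and high masses differ by $tN^{-d}$ per vertex. By \eqref{onearm}, the expected total of this difference is $O(N^{-\alpha})$. This proves the bound in total variation, with an arbitrarily small error.

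Finally, suppose that no member of $\mathcal N_{k,\eta'}(\cC)$ leaves $B_R$. Then $A(\cC)$ has arbitrarily small mass outside $B_R$. By (R1), it is contained in $B_{R+1}$ with high probability. \qed

\subsection{Proof of Theorem \ref{thm2}(2) and Corollary \ref{cor}}
Return to the heights $\lambda$ and $\lambda-t$. Take a joint subsequential limit of the field, $\Xi_N^\lambda$, the pivotal points with their depths, $\Xi_N^{\lambda-t}$, and the inclusion relation. Since $\lambda\ge0$, Corollary \ref{tight}(2) shows that no high cluster meeting a fixed ball escapes to infinity. Almost surely no Poisson point has depth exactly $t$. So links between clusters in a window converge to the edges of the graph that defines $\mathrm{Glue}_t$.

Let $A$ be a limiting low cluster. By Proposition \ref{stable}(1), it includes a limiting high cluster $\cC$. It then includes the whole component of $\cC$ in the graph, so this component is bounded. By Proposition \ref{stable}(2), $\mu_A$ is the sum of the masses in this component. All masses are nonzero, so $A$ includes no other high cluster. Since clusters are the supports of their masses, $A$ is the closure of the union of the component.

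Conversely, suppose that the component of $\cC$ is bounded. For large $R$, the first alternative in Proposition \ref{stable}(2) fails. So the corresponding lattice low cluster stays bounded and has a limit.

Thus $\Xi^{\lambda-t}=\mathrm{Glue}_t(\Xi^\lambda)$, with the stated inclusions, along every subsequence. Applying this to $t_1,\dots,t_m$ simultaneously proves Theorem \ref{thm2}.

For the corollary, dilation covariance follows by replacing $N$ with $N/r$. The minimum in Lemma \ref{compare} is defined through the continuum GFF alone, so it commutes with isometries. The same is then true of the limiting intensity and factorial moment measures, and of the limit at every height. It holds for the pivotal measures by \eqref{formula}, and for the joint limit by Theorem \ref{thm2}.

Finally, given a macroscopic $1$-cluster, consider the mass it gains in a large ball when the height is lowered to $0$. By \eqref{flood} and (R2), this gain has mean bounded below and bounded second moment. It therefore persists in the limit with positive probability. By Theorem \ref{thm2}, the pivotal measures cannot all vanish. \qed

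\end{document}
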